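\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title[Locally small positive loops]{On locally small positive loops of contactomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that on any closed contact manifold the Hamiltonian of a positive loop of contactomorphisms cannot be $\mathcal{C}^0$--small on a non--empty open set whose complement embeds into a Liouville fillable contact manifold. If instead the complement contains an overtwisted open set, we construct positive loops that are arbitrarily small on the given set.
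\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Positive loops of contactomorphisms entered contact topology with the work of Eliashberg and Polterovich \cite{EP}, where the contractible ones appear as the obstruction to orderability. Casals, Presas and Sandon \cite{CPS} asked how small such a loop can be. They showed that on a closed overtwisted contact $3$--manifold the Hamiltonian of a positive loop satisfies
$$\int_0^1\max_M H_t\,dt\geq C(\alpha)>0,$$
and they suggested that the same might hold for tight manifolds. Their bound was extended to overtwisted manifolds of all dimensions by Hern\'andez--Corbato, Mart\'in--Merch\'an and Presas \cite{HMP}. Albers, Fuchs and Merry \cite{AFM} proved it for hypertight and for Liouville fillable manifolds, with a constant given by Reeb periods; they also report an announcement by Sandon for contractible loops on arbitrary closed manifolds.

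These results say that the Hamiltonian is large somewhere, and give no information on where. In this article we show that it is large on open sets that can be prescribed in advance. Throughout, $M$ is connected and of dimension $2n+1\geq3$.

\begin{theorem}\label{thm:main}
Let $(M,\xi=\ker\alpha)$ be a closed contact manifold and $U\subset M$ a non--empty open set. Suppose that a neighborhood of $M\setminus U$ is contactomorphic to an open subset of a Liouville fillable contact manifold. Then there is a constant $C(\alpha,U)>0$ such that the Hamiltonian $H:M\times\S^1\longrightarrow\R^+$ of every positive loop of contactomorphisms satisfies
$$\int_0^1\sup_U H_t\,dt\geq C(\alpha,U).$$
\end{theorem}

The manifold $M$ may be tight or overtwisted, the loop need not be contractible, and nothing is assumed about the size of $H$ outside $U$. The hypothesis on $U$ is met in many situations.

\begin{corollary}\label{cor:main}
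Let $(M,\xi=\ker\alpha)$ be a closed contact manifold.
\begin{itemize}
\item[a.] There are no $\mathcal{C}^0$--small positive loops on $M$.
\item[b.] There is a compact isotropic complex $L\subset M$ such that the bound of Theorem \ref{thm:main} holds for every neighborhood $U$ of $L$. In dimension $3$ one can take for $L$ a Legendrian link.
\item[c.] If $M$ is Liouville fillable, the bound holds for every non--empty open set $U$.
\end{itemize}
\end{corollary}

Part a.\ is the case $U=M$, and part c.\ is immediate. For part b.\ let $L$ be the skeleton of a page $W$ of a supporting open book with Weinstein pages \cite{Gi}. A contact isotopy takes any compact subset of $M\setminus L$ into an arbitrarily small neighborhood of the skeleton of another page, see \cite[Proposition 3.5]{CM} and \cite[Section 2.4]{HS}. Such a neighborhood embeds into the ideal boundary of $W\times\C$. In dimension $3$ we can instead present $M$ by contact $(\pm1)$--surgery on a non--empty Legendrian link in the standard $\S^3$ \cite{DG}, and let $L$ be the dual link. A compact subset of $M\setminus L$ can be pushed off the standard neighborhood of $L$, and then it lies in $\S^3$. Thus, already in the setting of \cite{CPS}, the maximum over $M$ can be replaced by the supremum over an arbitrarily thin tube around a link.

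In view of part c.\ one would like to remove the hypothesis on $U$ altogether. Our second result shows that this is impossible on every overtwisted manifold.

\begin{theorem}\label{thm:flex}
Let $(M,\xi=\ker\alpha)$ be a closed contact manifold and $V\subset M$ an overtwisted open set. For every $\varepsilon>0$ there is a contractible positive loop of contactomorphisms whose Hamiltonian satisfies $H_t<\varepsilon$ on $M\setminus V$ for all $t$.
\end{theorem}

The energy detected in \cite{CPS} can therefore be concentrated in any neighborhood of a single overtwisted disc. For example, if $n=1$ and $M\setminus U$ is a ball with convex boundary, the two theorems show that a constant $C(\alpha,U)>0$ exists if and only if this ball is tight. In general they leave open the case in which $M\setminus U$ has tight interior but no neighborhood of it embeds into a fillable manifold. We also do not determine the best constant.

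Theorem \ref{thm:flex} implies that $M$ is not orderable, although our concern here is the bound outside $V$. Positive loops on some overtwisted $3$--manifolds were found by Casals and Presas \cite{CP}, and a contractible one on an overtwisted sphere by Hedicke \cite{He}. The closest quantitative results are those of del Pino and Nakamura \cite{PN}, who bound the energy of positive loops of Legendrians in terms of the size of an overtwisted disc in their complement.

The proof of Theorem \ref{thm:main} has two parts. First, as in \cite{CPS,HMP}, we embed $M$ with trivial normal bundle into a fillable manifold $Y$ of higher dimension. We do it so that the tubular neighborhood has infinite radius over $M\setminus U$. Second, we use the loop to sweep out a submanifold of this neighborhood. In \cite{CPS} this is a plastikstufe, swept out by an overtwisted disc. We use a Legendrian of $M$ instead, and obtain a non--negative isotopy of a Legendrian of $Y$. If the loop is small on $U$ then the two ends of this isotopy have to be joined by a short Reeb chord, while by construction they are not.

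The article is organized as follows. Section \ref{sec:prelim} collects the facts on Legendrian orderability and overtwisted manifolds that we need. In Section \ref{sec:legendrian} we construct the Legendrian isotopy associated to a positive loop. Section \ref{sec:proof} deduces Theorem \ref{thm:main} from an embedding result, which is proved in Section \ref{sec:embedding}. Section \ref{sec:proofflex} deduces Theorem \ref{thm:flex} from two propositions, which are proved in Section \ref{sec:ot}. One of them bears on the energy--capacity inequality in non--compact manifolds, see Remark \ref{rem:energy}. The proofs of the two theorems are independent.

\section{Preliminaries on positive isotopies and overtwisted manifolds}\label{sec:prelim}

Our general reference is \cite{Ge}. Contact structures are cooriented, contact embeddings preserve coorientations, and $\S^1=\R/\Z$. We write $R_t$ for the Reeb flow of the contact form in use. On $\C^m$ we take the Liouville form $\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$, and $B_\delta\subset\C^m$ is the open ball of radius $\delta$.

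The Hamiltonian of a contact isotopy $\phi_t$ is defined by $H_t\circ\phi_t=\alpha(\partial_t\phi_t)$. If $\phi^*\alpha=e^g\alpha$ we put $\phi_*H=(e^gH)\circ\phi^{-1}$. If $\phi_t$ and $\psi_t$ are generated by $H_t$ and $G_t$, then $\phi_t\psi_t$ and $\phi_t^{-1}\psi_t$ are generated respectively by
\begin{equation}\label{eq:product}
H_t+(\phi_t)_*G_t\qquad\mbox{and}\qquad(\phi_t^{-1})_*(G_t-H_t).
\end{equation}
An autonomous Hamiltonian satisfies $(\phi_t)_*H=H$. To \emph{cut off} an isotopy of contact embeddings near a compact set means to multiply its Hamiltonian by a compactly supported function with values in $[0,1]$, equal to $1$ near the moving image of this set. This preserves the sign of the Hamiltonian and does not increase its absolute value.

Let $\Sigma$ be a closed connected Legendrian in a closed contact manifold $(Y,\ker\beta)$. The Hamiltonian of a Legendrian isotopy $\Sigma_s$ is the function $h_s$ on $\Sigma_s$ obtained by evaluating $\beta$ on the velocity. On the universal cover of the isotopy class of $\Sigma$ we write $\Sigma'\preceq\Sigma''$ if there is a non--negative path from $\Sigma'$ to $\Sigma''$. Contact isotopies act on this cover and preserve $\preceq$. We call $\Sigma$ \emph{orderable} if its isotopy class contains no contractible positive loop. Examples are provided by a theorem of Chantraine, Colin and Dimitroglou Rizell; see also \cite{CHK}.

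\begin{theorem}[\cite{CCD}]\label{thm:ccd}
Let $F$ be an exact Lagrangian with Legendrian boundary in a Liouville domain. If the wrapped Floer cohomology of $F$ is non--zero, then $\partial F$ is not contained in a contractible positive loop of Legendrians.
\end{theorem}

We will use orderability through the next lemma. Its proof follows the arguments of Allais and Arlove on spectral selectors \cite{AA,AA2}. What matters for us is that the Hamiltonian has to be bounded only near $\Sigma$.

\begin{lemma}\label{lem:chord}
Let $\Sigma$ be orderable, $C>0$ and $\mathcal{T}=\bigcup_{0\leq c\leq C}R_c(\Sigma)$. Let $\Sigma_s$, $s\in[0,1]$, be a Legendrian isotopy starting at $\Sigma$. Suppose that $h_s\geq0$, that $h_0$ is not identically zero, and that $h_s<C$ on $\Sigma_s\cap\mathcal{T}$ for all $s$. Then $\Sigma_1$ intersects $R_c(\Sigma)$ for some $c\in(0,C]$.
\end{lemma}

\begin{proof}
We lift $\Sigma_s$ and $R_c(\Sigma)$ to the universal cover along the given paths. The points where some $h_s$ is at least $C$ form a compact set disjoint from $\mathcal{T}$. Hence there is a function $G$ on $Y$ that equals $C$ near $\mathcal{T}$ and is larger than $h_s$ on $\Sigma_s$ for all $s$. Its flow $\psi_t$ satisfies $\psi_t(\Sigma)=R_{Ct}(\Sigma)$, and the path $s\mapsto\psi_{1-s}(\Sigma_s)$ is negative. Lifting the square $(s,t)\mapsto\psi_t(\Sigma_s)$ we get $\Sigma_1\preceq R_C(\Sigma)$.

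Suppose that the conclusion fails. For $c\in(0,C]$ we can then cut off the backward Reeb flow so that it moves $R_C(\Sigma)$ to $R_c(\Sigma)$ and fixes $\Sigma_1$. Therefore
$$\Sigma_s\preceq\Sigma_1\preceq R_c(\Sigma)\qquad\mbox{for all }s\in[0,1],\ c\in(0,C].$$

Identify a neighborhood of $\Sigma$ with a neighborhood of the zero section in $(J^1\Sigma,dz-p\,dq)$, preserving the contact forms. For $\mathcal{C}^1$--small functions we write $f\preceq f'$ if their $1$--jets, lifted along linear paths, are so related. For a small $s>0$ the Legendrian $\Sigma_s$ is the $1$--jet of a non--zero function $b\geq0$. Thus $tb\preceq c$ for all $t\in[0,1]$ and all small constants $c>0$. Choose diffeomorphisms $d_1,\dots,d_k$ of $\Sigma$, isotopic to the identity, with $\sum b\circ d_i>0$. Fix a small $t>0$ and put $b_i=tb\circ d_i$.

Isotopies of $\Sigma$ induce contact isotopies of $J^1\Sigma$ that preserve the jets of constants. Cutting them off near the zero section we obtain $b_i\preceq c$. In the same way, adding the jet of a small function preserves the relation. Hence
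$$b_1+b_2+\dots+b_k\preceq c+b_2+\dots+b_k\preceq\dots\preceq kc.$$
If $kc<\min\sum b_i$, the linear path from $kc$ to $\sum b_i$ is positive. We get a contractible non--negative loop which is positive during a closed interval of time $I$. Apply to it $R_{\sigma(\cdot)}$, where $\sigma$ is a $\mathcal{C}^1$--small periodic function with $\sigma'>0$ outside $\Int I$. The result is a contractible positive loop, a contradiction.
\end{proof}

Overtwistedness is understood in the sense of Borman, Eliashberg and Murphy. Their $h$--principle is needed only for Theorem \ref{thm:flex}.

\begin{theorem}[{\cite[Theorem 1.2 and Corollary 1.4]{BEM}}]\label{thm:bem}
\leavevmode
\begin{itemize}
\item[a.] Let $O\subset M$ be open and connected. Let $\xi_0$ be an almost contact structure which is genuine near $M\setminus O$ and has an overtwisted disc $D\subset O$. Among structures that agree with $\xi_0$ near $(M\setminus O)\cup D$, the inclusion of contact structures into almost contact structures is a weak homotopy equivalence.
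\item[b.] Let $f$ be a smooth embedding of an open contact manifold into a connected overtwisted manifold of the same dimension. If $df$ is homotopic through injective bundle homomorphisms to a contact one, then $f$ is isotopic to a contact embedding.
\end{itemize}
\end{theorem}

\section{Positive loops and Legendrian isotopies}\label{sec:legendrian}

Let $\Lambda\subset M$ be a closed Legendrian and $\{\phi_t\}$ a positive loop with Hamiltonian $H_t$. In $(M\times\C^m,\alpha+\lambda)$ the Legendrians $\phi_s(\Lambda)\times e^{-i\pi s}\R^m$ form a loop, with Hamiltonian $H_s(y)-\frac{\pi}{2}|w|^2$ at the point $(y,w)$. We will keep only the part of this loop where the Hamiltonian is positive, and join it to the fixed Legendrian $\Lambda\times\R^m$ along the trace of its boundary.

\begin{proposition}\label{prop:twist}
Let $\varepsilon>0$ and $\overline H(y)=\max_tH_t(y)+\varepsilon$. There is a Legendrian isotopy $L_s\subset M\times\C^m$, $s\in[0,1]$, starting at $L_0=\Lambda\times\R^m$, with the following properties:
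\begin{itemize}
\item[a.] It is constant outside a compact subset of $\big\{\frac{\pi}{2}|w|^2<\overline H(y)\big\}$.
\item[b.] Its Hamiltonian satisfies $0\leq h_s(y,w)<\overline H(y)$, and $h_0$ is not identically zero.
\item[c.] $L_1\cap(M\times\R^m)\subset L_0$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\phi_\theta^*\alpha=e^{g_\theta}\alpha$ and choose $\eta>0$ with $\eta\max e^{g}<\min(\varepsilon,\min H)$. Let $\chi:\R\longrightarrow[0,1]$ be a smooth function, equal to $1$ for $u\leq-\eta$ and to $0$ for $u\geq\eta$, strictly decreasing in between, and such that $\chi(-u)=1-\chi(u)$. Put
$$f(u)=\int_u^\infty\chi,\qquad A(u)=f(u)+u\chi(u).$$
Then $A'=u\chi'$, the function $A$ vanishes for $|u|\geq\eta$, and $0\leq f(u)\leq\max(-u,0)+\eta$. In $M\times\R^2$, with coordinates $(x,\theta,u)$ and contact form $\alpha-u\,d\theta$, the maps
$$\Lambda\times\R\longrightarrow M\times\R^2,\qquad(x,u)\longmapsto\big(R_{sA(u)}(x),\,s\chi(u),\,u\big)$$
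are Legendrian embeddings. The Hamiltonian of this family is $A-u\chi=f$.

We now apply the diffeomorphism
$$\Gamma(x,\theta,u)=(y,\theta,\tau),\qquad y=\phi_\theta(x),\quad\tau=H_\theta(y)+e^{g_\theta(x)}u,$$
which satisfies $\Gamma^*(\alpha-\tau\,d\theta)=e^{g_\theta}(\alpha-u\,d\theta)$. Let $L'_s$ be the part of the resulting Legendrian where $\tau\geq0$. By the choice of $\eta$ we have $\tau>0$ whenever $u\geq-\eta$. Define
$$L_s=\Big\{\big(y,\sqrt{2\tau/\pi}\;e^{-i\pi\theta}v\big):\ (y,\theta,\tau)\in L'_s,\ v\in\R^m,\ |v|=1\Big\}.$$
For $\tau>0$ the map $(\theta,\tau,v)\mapsto w=\sqrt{2\tau/\pi}\,e^{-i\pi\theta}v$ is an immersion that pulls $\lambda$ back to $-\tau\,d\theta$. The part of $L_s$ with $u<-\eta$ is an open subset of $\phi_s(\Lambda)\times e^{-i\pi s}\R^m$, and it contains all the points with $\tau=0$. Hence $L_s$ is a smooth family of properly immersed Legendrians, and $L_0=\Lambda\times\R^m$.

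A point $w\neq0$ determines $\tau$, and it determines $(\theta,v)$ with $\theta\in[0,1]$ up to the identification of $(0,v)$ with $(1,-v)$. So a double point can occur only for $s=1$, between a point with $u\geq\eta$ and one with $u\leq-\eta$. Since $\phi_0=\phi_1=\mathrm{id}$, the first has $\tau\geq H_0(y)+\eta$ and the second has $\tau\leq H_0(y)-\eta$. Thus every $L_s$ is embedded.

The part with $u\geq\eta$ does not depend on $s$. On the rest $\frac{\pi}{2}|w|^2=\tau<H_\theta(y)+\varepsilon$, which gives a. The Hamiltonian of $L_s$ is $e^{g_\theta}f(u)$. Since $\tau\geq0$ we have $-e^{g_\theta}u\leq H_\theta(y)$, and so $0\leq h_s<H_\theta(y)+\varepsilon$. Moreover $h_0=H_0$ on $\Lambda\times\{0\}$, which gives b. Finally, a point of $L_1$ with $w\in\R^m$ has $\theta\in\{0,1\}$. Then $|u|\geq\eta$, so that $A(u)=0$ and $y\in\Lambda$. This is c.
\end{proof}

Property c.\ is the reason why no control on the derivatives of $H$ will be needed. The intermediate Legendrians $\phi_\theta(\Lambda)$ may be very complicated, but they lie over points of $\C^m\setminus\R^m$, and the Reeb flow does not move the coordinate $w$.

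\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

To apply Lemma \ref{lem:chord} we have to place the previous construction in a closed manifold. This is done by the following result, whose proof is given in the next section.

\begin{proposition}\label{prop:embedding}
Let $M$ and $U$ be as in Theorem \ref{thm:main} and $m=n+2$. There are a compact set $N\subset M$ with $M\setminus U\subset\Int N$, a non--empty closed Legendrian $\Lambda\subset M\setminus N$ and a number $\delta>0$ such that
$$Z=(M\times B_\delta)\cup(\Int N\times\C^m)\subset\big(M\times\C^m,\ker(\alpha+\lambda)\big)$$
embeds as an open subset of a closed contact manifold $(Y,\ker\beta)$, with $\beta=\alpha+\lambda$ on $M\times B_\delta$. Moreover $Y$ contains a closed connected orderable Legendrian $\Sigma$, disjoint from the closure of $\Int N\times\C^m$, with
$$\Sigma\cap Z=\Lambda\times(\R^m\cap B_\delta).$$
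\end{proposition}

Fix these data. Choose $0<C\leq\pi\delta^2/2$ so small that $R_c(\Sigma)\cap\Sigma=\emptyset$ for $0<c\leq C$, and that $\mathcal{T}=\bigcup_{0\leq c\leq C}R_c(\Sigma)$ is disjoint from $\Int N\times\C^m$. In particular
\begin{equation}\label{eq:T}
\mathcal{T}\cap Z\subset U\times B_\delta.
\end{equation}
We claim that Theorem \ref{thm:main} holds with $C(\alpha,U)=C$.

Suppose that a positive loop has $\int_0^1\sup_UH_t\,dt<C$. Take a smooth periodic function $\mu(t)>\sup_UH_t$ with $\int_0^1\mu<C$, and use $\int_0^t\mu\big/\int_0^1\mu$ as the new time. After this reparametrization the function $\overline H$ of Proposition \ref{prop:twist} satisfies $\overline H<C$ on $U$, provided that $\varepsilon$ is small.

The set $\{\frac{\pi}{2}|w|^2<\overline H(y)\}$ is then contained in $Z$: over $U$ this follows from $C\leq\pi\delta^2/2$, and the other points of $M$ belong to $\Int N$. Since $\Sigma\cap Z=L_0\cap Z$, the formula
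$$\Sigma_s=(\Sigma\setminus Z)\cup(L_s\cap Z)$$
defines a non--negative Legendrian isotopy of $\Sigma$, whose Hamiltonian is not identically zero at $s=0$. This Hamiltonian vanishes outside $Z$. By (\ref{eq:T}) and property b.\ it is smaller than $C$ at the points of $\mathcal{T}$.

Lemma \ref{lem:chord} gives a point $p\in\Sigma_1\cap R_c(\Sigma)$ with $0<c\leq C$. By the choice of $C$ we have $p\notin\Sigma$. Hence $p\in L_1\cap Z$, and so $p\in M\times B_\delta$ by (\ref{eq:T}). The set $M\times B_\delta$ is invariant under the Reeb flow, which acts on it by $(y,w)\mapsto(R_c(y),w)$. Since $p\in R_c(\Sigma)$, it follows that $p\in M\times\R^m$. Property c.\ now gives $p\in L_0\cap Z\subset\Sigma$. This contradiction proves Theorem \ref{thm:main}.

\section{Contact embeddings with large neighborhoods}\label{sec:embedding}

In this section we prove Proposition \ref{prop:embedding}. The hypothesis on $U$ provides the infinite part of $Z$. The rest of $M$ will be embedded after subcritical surgeries, by means of Gromov's $h$--principle in its relative form.

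\begin{theorem}[{\cite[3.4.3]{Gr}, \cite[12.3.1]{EM}}]\label{thm:gromov}
Let $f:(M',\xi)\longrightarrow(T,\xi_T)$ be a smooth embedding of codimension at least $4$. Suppose that $df$ is homotopic, through monomorphisms covering $f$, to a monomorphism $\Phi$ that satisfies $\Phi^{-1}(\xi_T)=\xi$ and is conformally symplectic on $\xi$. Then $f$ is isotopic to a contact embedding whose differential is homotopic to $\Phi$ through monomorphisms with these two properties. If the given homotopy is constant near a closed set with relatively compact complement, then nothing has to be changed near this set.
\end{theorem}

If $U=M$ we replace it by the complement of a point. Choose compact domains with smooth boundary $N$ and $N'\neq M$ such that
$$M\setminus U\subset\Int N\subset N\subset\Int N',$$
and such that a neighborhood of $N'$ is identified with an open subset of the boundary of a Liouville domain $(X,\lambda_X)$. Moving $\partial X$ in the completion $\widehat X$, we can assume that $\lambda_X$ restricts to $\alpha$ near $N'$. Put $P=M\setminus\Int N'$.

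The ideal boundary $Y$ of $\widehat X\times\C^m$ is Liouville fillable, and it contains $\big(\partial X\times\C^m,\ker(\lambda_X+\lambda)\big)$ as an open subset. Consider the open set
$$T=(\partial X\setminus N)\times\C^m\subset Y.$$
We will attach Weinstein handles along spheres in $T$ that are disjoint from $N'\times\{0\}$, and keep the names $T\subset Y$ for the surgered manifolds. Thus $Y$ remains Liouville fillable and contains $N\times\C^m$, and $T$ remains an open set disjoint from $N\times\C^m$.

\begin{lemma}\label{lem:formal}
After finitely many such surgeries, the inclusion $\partial P\times\{0\}\subset T$ extends to a map $f:P\longrightarrow T$, and the identification $\xi\oplus\C^m=\xi_T$ along $\partial P$ extends to an isomorphism of symplectic bundles $\Phi:\xi\oplus\C^m\longrightarrow f^*\xi_T$.
\end{lemma}

\begin{proof}
We fix compatible complex structures, triangulate $P$, and extend $f$ and $\Phi$ one simplex at a time, keeping $f$ piecewise smooth. There is no obstruction for vertices. Let $\sigma$ be a simplex of dimension $d$, with $1\leq d\leq2n+1$, on whose boundary $f$ and $\Phi$ are defined. A trivialization of $\xi|_\sigma$ and $\Phi$ give a trivialization
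$$\Psi:\partial\sigma\times\C^{n+m+1}\longrightarrow f^*\xi_T\oplus\C,$$
where the last summand is spanned by the Liouville and Reeb directions. Identify $\partial\sigma$ with the attaching sphere $\S^{d-1}\subset\R^d\subset\C^{n+m+1}$ of the model Weinstein $d$--handle. The unit sphere of $\C^{n+m+1}$ is $(d-1)$--connected, so after a homotopy $\Psi$ is unitary and sends the inner normal of $\S^{d-1}$ in $\R^d$ to the Liouville direction. It then restricts to an isotropic monomorphism $T\S^{d-1}\longrightarrow\xi_T$, together with a trivialization of its symplectic normal bundle.

By the $h$--principle for isotropic immersions \cite[Chapter 7]{CE} these data are realized, up to homotopy, by a framed isotropic sphere in $T$. Since $2n+(2n+1)<\dim T$, we can take it embedded, and disjoint from $N'\times\{0\}$ and from the image of $f$. Attach a thin Weinstein handle along this sphere. By construction $f$ and $\Psi$ now extend over $\sigma$, with values in the cobordism and its tangent bundle. The dual handle has index $2n+2m+2-d>d$, so the extension can be pushed into the new $T$, relative to $\partial\sigma$. This extends $\Phi\oplus\mathrm{id}_\C$ over $\sigma$. As $\pi_d\big(U(n+m+1),U(n+m)\big)=0$, the isomorphism $\Phi$ extends as well.
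\end{proof}

Extend $f$ to $M\setminus N$ by $x\mapsto(x,0)$, and extend $\Phi$ accordingly. We can assume that both are standard near $N'\setminus N$. Since $2\dim M<\dim T$, we can also assume that $f$ is a smooth embedding. Sending Reeb field to Reeb field we extend $\Phi|_\xi$ to a monomorphism of tangent bundles. The space of injective linear maps $\R^{2n+1}\longrightarrow\R^{2n+2m+1}$ is $(2m-1)$--connected, so this monomorphism is homotopic to $df$ relative to a neighborhood of $N'\setminus N$.

Theorem \ref{thm:gromov} now gives a contact embedding $M\longrightarrow Y$ which is standard near $N'$ and maps $P$ into $T$. Its symplectic normal bundle has a trivialization extending the standard one near $N'$. By the neighborhood theorem \cite[Section 2.5.3]{Ge} it extends to a contact embedding of $M\times B_\delta$. This extension can be taken to be the inclusion on $N'\times B_\delta$, because Moser's vector field vanishes where the contact forms already agree. For small $\delta$ the set $P\times B_\delta$ is mapped into $T$, and so it misses $N\times\C^m$. Hence we have embedded $Z$ into $Y$.

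It remains to find $\Sigma$. Fix $x_0\in\Int P$. Attach one more $1$--handle, away from $M\times\{0\}$, joining the component of $T$ that contains $(x_0,0)$ to the boundary of the disc cotangent bundle of $\S^{n+m+1}$. We include the new part of the boundary in $T$, and decrease $\delta$ if necessary. Let $F$ be a cotangent fiber disjoint from the handle. It meets the zero section, a closed exact Lagrangian, transversely in one point. Their Floer cohomology over $\Z/2$ is therefore a non--zero unital module over the wrapped Floer cohomology of $F$, which consequently does not vanish. By Theorem \ref{thm:ccd} the sphere $\Sigma=\partial F\subset T$ is orderable.

We now move $\Sigma$ into position. Take coordinates centered at $x_0$ with $\alpha=dz-p\,dq$ and write $w=a+ib$. Then $\alpha+\lambda=dz'-p\,dq-b\,da$, where $z'=z+\frac12a\cdot b$. Let $\chi:[0,\infty)\longrightarrow[0,\infty)$ be a smooth unbounded function that vanishes on $[0,1]$ and has positive derivative on $(1,\infty)$. For small $r>0$ the front
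$$(z')^2=\big(r^2-|q|^2-r^2\chi(|a|/r)\big)^3$$
defines a Legendrian sphere in $\Int P\times B_\delta$. Near $M\times\{0\}$ it coincides with $\Lambda\times\R^m$, where $\Lambda\subset\Int P$ is the unknot with front $z^2=(r^2-|q|^2)^3$. Removing a small open disc away from $M\times\{0\}$ we get a closed Legendrian disc $S$.

Any two closed Legendrian discs in a connected contact manifold are related by a compactly supported contact isotopy, as one sees by shrinking them towards their centers. After an isotopy in $T$ we can thus assume that $S\subset\Sigma$. Since $\dim\Sigma+\dim M<\dim Y$, a generic Legendrian perturbation supported near $\Sigma\setminus\Int S$ achieves $\Sigma\cap(M\times\{0\})=\Lambda\times\{0\}$. After decreasing $\delta$ we have $\Sigma\cap(M\times B_\delta)=\Lambda\times(\R^m\cap B_\delta)$, and $\alpha+\lambda$ extends from $M\times B_\delta$ to a contact form $\beta$ on $Y$. Finally $\Sigma$ lies in the open set $T$, which is disjoint from $N\times\C^m$. This proves Proposition \ref{prop:embedding}.

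\section{Proof of Theorem \ref{thm:flex}}\label{sec:proofflex}

Let $\G$ be the universal cover of the identity component of the contactomorphism group of $M$. For an open set $O$, let $\G(O)\subset\G$ consist of the classes of isotopies with compact support in $O$. If $O$ is a union of open sets $O_i$, then $\G(O)$ is generated by the groups $\G(O_i)$; this is the fragmentation lemma \cite{Ba}. Conjugation by an element of $\G$ depends only on its time--$1$ map, and classes of isotopies with disjoint supports commute.

Theorem \ref{thm:flex} follows from two statements, which will be proved in the next section.

\begin{proposition}\label{prop:upper}
For every overtwisted open set $V\subset M$ there are an overtwisted open set $V'\subset V$ and an element $\kappa\in\G(V)$ with the following property. For every $f\in\G(V')$ the class $f^{-1}\kappa$ is represented by a non--negative isotopy with compact support in $V$.
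\end{proposition}

\begin{proposition}\label{prop:null}
Let $V\subset M$ be an overtwisted open set. Every element of $\G$ is represented by isotopies for which $\int_0^1\sup_{M\setminus V}|H_t|\,dt$ is arbitrarily small.
\end{proposition}

Let $V$ be as in Theorem \ref{thm:flex}. Choose an overtwisted open set $V_2$ with $\overline{V_2}\subset V$. Proposition \ref{prop:upper}, applied to $V_2$, gives $V_1\subset V_2$ and $\kappa\in\G(V_2)$. Choose an overtwisted open set $V_0$ with $\overline{V_0}\subset V_1$, and a function $\chi:M\longrightarrow[0,1]$ supported in $V_1$ and equal to $1$ on $V_0$. We can assume that $\varepsilon$ is so small that $R_t(\supp\chi)\subset V_1$ and $R_t(\overline{V_2})\subset V$ for $|t|\leq\varepsilon$.

We define an isotopy $\psi_t$, with Hamiltonian $E_t$, in two stages. By Proposition \ref{prop:null} for $V_0$ and a reparametrization, we can choose $\psi_t$ for $t\in[0,\frac12]$, stationary near both ends, so that it represents $(R_\varepsilon\kappa)^{-1}$ and $|E_t|\leq\varepsilon/2$ outside $V_0$. Let $k$ be the maximum of $|E|$ on $M\times[0,\frac12]$, and let $\Phi_t$ be the flow of
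$$G=\varepsilon+k\chi.$$
Then $G+E_t>0$ for $t\leq\frac12$. By (\ref{eq:product}) the isotopy $R_{-\varepsilon t}\Phi_t$ is generated by $k\chi\circ R_{\varepsilon t}$, so $f=R_{-\varepsilon}\Phi_1$ belongs to $\G(V_1)$. For $t\in[\frac12,1]$ we continue $\psi_t$ by a non--negative isotopy supported in $V_2$ that represents $f^{-1}\kappa$, again stationary near both ends. In $\G$ we have
$$\psi_1=f^{-1}\kappa\,(R_\varepsilon\kappa)^{-1}=\Phi_1^{-1}.$$

Thus $\Phi_t\psi_t$ is a contractible loop. Its Hamiltonian $H_t=(\Phi_t)_*(G+E_t)$ is positive. It equals $G$ near $t=0$ and $t=1$, so it is smooth on $M\times\S^1$. Near a point $y\notin V$ we have $\Phi_t^{-1}=R_{-\varepsilon t}$, and $R_{-\varepsilon t}(y)\notin\overline{V_2}$. Hence $H_t(y)\leq3\varepsilon/2$. Since $\varepsilon$ can be taken arbitrarily small, Theorem \ref{thm:flex} follows.

\section{Contact isotopies in overtwisted domains}\label{sec:ot}

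We first put the $h$--principle in the form in which it will be used for both propositions.

\begin{lemma}\label{lem:move}
Let $X_0,X_1\subset M$ be open sets, $B\subset M$ a compact set and $D$ an overtwisted disc. Let $f_t$ be a smooth isotopy with compact support in $X_0\setminus D$ such that $f_0=\mathrm{id}$ and $f_1(B)\subset X_1$. Suppose that
$$O_0=X_0\setminus f_1(B),\qquad O_1=X_0\cap X_1\qquad\mbox{and}\qquad O_0\cap O_1$$
are connected and contain $D$. Then there is $g\in\G(X_0)$ with $g(B)\subset X_1$.
\end{lemma}

\begin{proof}
Note that $X_0=O_0\cup O_1$ is connected. All the homotopies below are constant near $D$. The path $\xi_t=(f_{1-t})_*\xi$ ends at $\xi$ and is constant outside a compact set $S\subset X_0\setminus D$. Take a function $\mu:M\longrightarrow[0,1]$ with compact support in $O_0$ and equal to $1$ near $S\setminus O_1$. We evaluate the path at a time that depends on the point. In this way, as a path of almost contact structures, $\xi_t$ is homotopic with fixed endpoints to the concatenation of $\xi_{t\mu}$ and $\xi_{\mu+t(1-\mu)}$. These two paths have compact support in $O_0$ and $O_1$ respectively.

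Their common endpoint $\xi_\mu$ is genuine outside a compact subset of $(O_0\cap O_1)\setminus D$. By Theorem \ref{thm:bem}.a for $O_0\cap O_1$ we can deform the two paths so that this endpoint becomes a contact structure. By the same theorem for $O_0$ and $O_1$ we can then deform them, with fixed endpoints, into paths of contact structures supported in $O_0$ and $O_1$. By Gray stability these are induced by isotopies $a_t$ and $b_t$ with compact support in $O_0$ and $O_1$. The map $g=b_1a_1f_1$ is a contactomorphism, and $g(B)=b_1f_1(B)\subset X_1$.

Let $g_t$ be the concatenation of the three isotopies. By construction the loop $(g_t)_*\xi$ is contractible through almost contact structures, with compact support in $X_0\setminus D$. By Theorem \ref{thm:bem}.a for $X_0$ it is so through contact structures. Gray stability, applied to the contraction, deforms $g_t$ with fixed endpoints into a contact isotopy with compact support in $X_0$.
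\end{proof}

We turn to Proposition \ref{prop:upper}. For $f,g\in\G(V)$ write $f\preceq g$ if $f^{-1}g$ is represented by a non--negative isotopy with compact support in $V$. This relation is transitive and invariant under left and right multiplication in $\G(V)$.

\begin{lemma}\label{lem:loop}
There are a connected overtwisted open set $O\subset V$ and elements $b\preceq1\preceq a$ of $\G(V)$ whose time--$1$ maps agree on $O$ and displace $O$ from itself.
\end{lemma}

\begin{proof}
Consider $\R^2\times\S^1$ with the contact form $\alpha_0=\cos r\,dz+r\sin r\,d\theta$, and the overtwisted disc $\Delta=\{r\leq\pi,\ z=0\}$ with center $o$. We first construct a loop of contactomorphisms that is positive along the orbits of all the points of $\Delta$.

For $y$ close to $o$ choose contactomorphisms $\sigma^y$ supported in a small ball around $o$, depending smoothly on $y$, with $\sigma^y(o)=y$ and $\sigma^o=\mathrm{id}$. Letting $y$ run many times along a small positively transverse circle through $o$, we get a loop $\sigma_t$ with $\alpha_0(\partial_t\sigma_t(o))>1$. Let $\psi_t$ be $\sigma_t$ followed by the translation $z\mapsto z-t$, whose Hamiltonian is $-\cos r$. Then $\alpha_0(\partial_t\psi_t)>0$ on a rotation invariant neighborhood of $\{o\}\cup\partial\Delta$. The rotation $\rho_t$ by the angle $2\pi t$ preserves $\Delta$. Its Hamiltonian $2\pi r\sin r$ is non--negative on $\Delta$ and vanishes there only on $\{o\}\cup\partial\Delta$. By (\ref{eq:product}), for a large integer $k$ the loop $\ell_t=\psi_t\rho_{kt}$ satisfies $\alpha_0(\partial_t\ell_t)>0$ on $\Delta$, and so on an open neighborhood $O_\Delta\subset\{|z|<\frac14\}$ of $\Delta$.

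Write $\ell_t^*\alpha_0=e^{g_t}\alpha_0$. The maps $(x,w)\mapsto(\ell_t(x),e^{g_t(x)/2}w)$ form a loop of contactomorphisms of
$$Q=\big(\R^2\times\S^1\times\C^{n-1},\ker(\alpha_0+\lambda)\big),$$
which we still call $\ell_t$. It is positive along the orbits of $O_\Delta\times\C^{n-1}$. The product of an overtwisted $3$--manifold with $\C^{n-1}$ is overtwisted \cite{CMP}, so we can choose a connected overtwisted open set $O$ with compact closure in $O_\Delta\times\C^{n-1}$. Cutting off the translation in $z$ we get a compactly supported contact isotopy $d_t$ of $Q$ with $d_1(O)\cap O=\emptyset$. For a large integer $j$ the isotopy $d_t\ell_{jt}$ is positive, and $d_t\ell_{-jt}$ is negative, along the orbits of a neighborhood of $\overline O$. We define $a$ and $b$ by cutting them off near $\overline O$.

It remains to embed $Q$ into $V$. A smooth isotopy shrinks $Q$ into a small neighborhood of the transverse circle $\{r=0,\ w=0\}$, and such a neighborhood has a contact embedding into every contact manifold of the same dimension. Covering the isotopy by contact bundle isomorphisms we see that Theorem \ref{thm:bem}.b applies, with an overtwisted component of $V$ as target.
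\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
We adapt to the relation $\preceq$ the commutator arguments of Burago, Ivanov and Polterovich \cite{BIP}. Take $O$, $a$ and $b$ from Lemma \ref{lem:loop}, and write $[f,g]=fgf^{-1}g^{-1}$.

First we bound all the commutators of $\G(O)$ by one element. The element $c=b^{-1}a$ is the identity on $O$, so it commutes with $\G(O)$. For $f,g\in\G(O)$ the element $f'=afa^{-1}=bfb^{-1}$ also commutes with $\G(O)$. We have
$$(f')^{-1}f=bc\,(f^{-1}a^{-1}f)\preceq a,\qquad f^{-1}f'=(f^{-1}bf)\,b^{-1}\preceq ca^{-1},$$
and therefore
\begin{equation}\label{eq:commutator}
[f,g]=\big((f')^{-1}f\big)\,g\,\big(f^{-1}f'\big)\,g^{-1}\preceq ac\,(ga^{-1}g^{-1})\preceq ac.
\end{equation}

Next we choose $V'$. By Theorem \ref{thm:bem}.b the set $O$ contains three disjoint closed balls $B_0,B_1,B_2$ with overtwisted interiors. Let $B\subset O$ be a closed ball that contains $B_0\cup B_1$ and misses $B_2$. A smooth isotopy of $O$, supported away from an overtwisted disc in $\Int B_2$, takes $B$ to a small ball in $\Int B_2$. By Lemma \ref{lem:move} some element of $\G(O)$ takes $B$ into $\Int B_2$. Likewise some element takes $B_2$ into $\Int B_1$. Their composition $h$ satisfies $h(B)\subset B\setminus B_0$, and so the sets $h^j(B_0)$, $j\geq0$, are pairwise disjoint. Put $V'=\Int B_0$.

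Let $f=f_0f_1\cdots f_k$ be a product of commutators $f_j$ of $\G(V')$, and put
$$F=\prod_{j=0}^kh^jf_jh^{-j},\qquad G=\prod_{j=0}^{k-1}h^j(f_{j+1}\cdots f_k)h^{-j}.$$
The groups $h^j\G(V')h^{-j}$ commute with each other. Hence $F$ is a single commutator of $\G(O)$, and $FG=f\,hGh^{-1}$. So $f=F\,[G,h]$, and (\ref{eq:commutator}) gives $f\preceq\kappa$ with $\kappa=(ac)^2$.

It is now enough to bound each element of $\G(V')$ by a product of commutators of $\G(V')$. Around any point of $V'$ take a Darboux chart and a function $u\geq0$ with small support, positive at the point and non--increasing along the orbits of the contact dilation. Cutting off the dilation we get $\psi\in\G(V')$ with $\psi_*u\geq2u$, for the standard form of the chart. By (\ref{eq:product}) the flow $\phi_t$ of $u$ satisfies $\phi_{2t}\preceq\psi\phi_t\psi^{-1}$, that is $\phi_t\preceq[\psi,\phi_t]$, for $t\geq0$. Again by (\ref{eq:product}), every element of $\G(\{u>0\})$ is bounded above by some $\phi_t$. The fragmentation lemma concludes the proof.
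\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:null}]
For $f\in\G$ let $\nu(f)$ be the infimum of $\int_0^1\sup_{M\setminus V}|H_t|\,dt$ over the isotopies that represent $f$. Concatenating and reversing paths we see that $\nu(fg)\leq\nu(f)+\nu(g)$ and $\nu(f^{-1})=\nu(f)$. We can assume that $V$ is connected. Since $\nu$ vanishes on $\G(V)$, by fragmentation it suffices to show that each point $x\notin V$ has a neighborhood $O$ with $\nu=0$ on $\G(O)$.

Fix an overtwisted disc $D\subset V$. In $(\R^{2n+1},\ker(dz-p\,dq))$, with $q_1$ as first coordinate, consider the boxes
$$B=[-1,1]^{2n+1},\qquad Q=(-2,6)\times(-2,2)^{2n},\qquad\widehat Q=[-3,7]\times[-3,3]^{2n}.$$
Take an embedded isotropic arc $\gamma:[-3,7]\longrightarrow M\setminus D$ with $\gamma(0)=x$ and $\gamma([1,7])\subset V$. Take also a path in $V$ from $\gamma(7)$ to $D$ that avoids $\gamma([-3,2])$. Linear contact scalings shrink $\widehat Q$ into any neighborhood of its $q_1$--axis. By the isotropic neighborhood theorem we can thus regard $\widehat Q$ as a thin box along $\gamma$, disjoint from $D$, such that $\widehat Q\cap\{q_1\geq1\}\subset V$ and the path avoids $\widehat Q\cap\{q_1\leq2\}$. Let $V'$ be the component of $V\setminus(\widehat Q\cap\{q_1\leq2\})$ that contains $D$. Then
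$$V'\cap\widehat Q=\widehat Q\cap\{q_1>2\}.$$
Let $K$ be the maximum on $\widehat Q$ of the ratio of $\alpha$ to $dz-p\,dq$. For small $\delta>0$ define the open sets
$$X_j=V'\cup\big(Q\cap\{z\notin j\delta+2\delta\Z\}\big),\qquad j=0,1.$$
Each of them consists of $V'$ and of disjoint thin slabs $Q\cap\{|z-z_0|<\delta\}$.

We claim that
\begin{equation}\label{eq:slab}
\nu\leq2K\delta\quad\mbox{on }\G(X_0)\mbox{ and on }\G(X_1).
\end{equation}
We conjugate by a contraction, as Hedicke and Shelukhin do in \cite{HS}. Let $\chi=\chi(q_1)$ take values in $[0,1]$, with $\chi=1$ for $q_1\leq1$ and $\chi=0$ for $q_1\geq\frac32$. For $s\in[0,1)$ define $c_s$ to be the identity on $V'$, and on the slab centered at $z_0$ put
$$c_s(q,p,z)=\Big(q,\ (1-s\chi)p-s(z-z_0)\nabla\chi,\ z_0+(1-s\chi)(z-z_0)\Big).$$
This map multiplies $dz-p\,dq$ by $1-s\chi$. It preserves $q$ and the condition $|z-z_0|<\delta$, and for small $\delta$ it takes values in $\widehat Q$. Hence $c_s:X_j\longrightarrow M$ is an isotopy of contact embeddings, and $|\alpha(\partial_sc_s)|\leq K\delta$.

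Let $f\in\G(X_j)$ be generated by $H_t$, with compact support in $X_j$. Cutting off the contraction up to time $s$ near this support, we get $c\in\G$ with $\nu(c)\leq K\delta$. The element $cfc^{-1}$ is generated by $(c_s)_*H_t$. A point of $X_j$ whose image is not in $V$ lies in a slab and has $\chi=1$, so this Hamiltonian is $O(1-s)$ outside $V$. Letting $s\to1$ in $\nu(f)\leq2\nu(c)+\nu(cfc^{-1})$ we obtain (\ref{eq:slab}).

We now move $B$ into $X_1$ by an element of $\G(X_0)$. Let $\mu:\R\longrightarrow[0,1]$ vanish near $2\delta\Z$ and equal $1$ near $\delta+2\delta\Z$. Multiply the vector field $4\mu(z)\partial_{q_1}$ by a function with compact support in $Q$ that equals $1$ on $[-1,5]\times[-1,1]^{2n}$. Its flow $f_t$ has compact support in $X_0\setminus D$, and $f_1(B)$ is obtained from $B$ by replacing the condition $|q_1|\leq1$ with $|q_1-4\mu(z)|\leq1$. The points of $f_1(B)$ with $z\in\delta+2\delta\Z$ have $q_1\geq3$, so $f_1(B)\subset X_1$.

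Let us check that the three sets of Lemma \ref{lem:move} are connected; they clearly contain $D$. Inside any of them, a point of $Q$ can be joined to the connected set $Q\cap\{q_1>5\}$ by first increasing $|p_1|$ beyond $1$ and then increasing $q_1$. A point outside $Q$ lies in $V'$, and a path in $V'$ from it to $Q$ enters $Q$ before it can meet the compact set $f_1(B)\subset Q$. Thus the lemma applies and gives $g\in\G(X_0)$ with $g(B)\subset X_1$.

For $f\in\G(\Int B)$ we have $gfg^{-1}\in\G(X_1)$, and by (\ref{eq:slab})
$$\nu(f)\leq2\nu(g)+\nu(gfg^{-1})\leq6K\delta.$$
Neither $B$ nor $K$ depends on $\delta$. Hence $\nu(f)=0$, which proves the proposition and completes the proof of Theorem \ref{thm:flex}.
\end{proof}

\begin{remark}\label{rem:energy}
Proposition \ref{prop:null} has a consequence that should be pointed out. Lift its isotopies to the symplectization of $M$, and compare each lifted Hamiltonian with the one obtained by making it vanish near a small ball lying over $M\setminus\overline V$. One finds that this ball is displaced by compactly supported Hamiltonian isotopies of arbitrarily small energy, with no uniform bound on their supports. The energy--capacity inequality is stated in \cite{LM} without any hypothesis at infinity, and in that generality it is incompatible with Proposition \ref{prop:null}, whose only non--elementary ingredient is Theorem \ref{thm:bem}.a. There is no conflict with the inequality for closed or geometrically bounded manifolds. The corresponding Lagrangian and Legendrian rigidity statements are already known to fail in the presence of an overtwisted end, see \cite{Mu,PN}.
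\end{remark}

\begin{thebibliography}{HMP}

\bibitem[AFM]{AFM} P. Albers, U. Fuchs and W. J. Merry, \textit{Positive loops and $L^\infty$--contact systolic inequalities}, arXiv:1602.01383.

\bibitem[AA1]{AA} S. Allais and P.-A. Arlove, \textit{Spectral selectors and contact orderability}, arXiv:2309.10578.

\bibitem[AA2]{AA2} S. Allais and P.-A. Arlove, \textit{$C^1$--local flatness and geodesics of the Legendrian spectral distance}, preprint, 2024.

\bibitem[Ba]{Ba} A. Banyaga, \textit{The structure of classical diffeomorphism groups}, Kluwer, 1997.

\bibitem[BEM]{BEM} M. S. Borman, Y. Eliashberg and E. Murphy, \textit{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem[BIP]{BIP} D. Burago, S. Ivanov and L. Polterovich, \textit{Conjugation--invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008).

\bibitem[CHK]{CHK} D. Cant, J. Hedicke and E. Kilgore, \textit{Extensible positive loops and vanishing of symplectic cohomology}, preprint, 2023.

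\bibitem[CMP]{CMP} R. Casals, E. Murphy and F. Presas, \textit{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. 32 (2019).

\bibitem[CP]{CP} R. Casals and F. Presas, \textit{On the strong orderability of overtwisted 3--folds}, Comment. Math. Helv. 91 (2016).

\bibitem[CPS]{CPS} R. Casals, F. Presas and S. Sandon, \textit{On the non--existence of small positive loops of contactomorphisms on overtwisted contact manifolds}, arXiv:1403.0350.

\bibitem[CCD]{CCD} B. Chantraine, V. Colin and G. Dimitroglou Rizell, \textit{Positive Legendrian isotopies and Floer theory}, Ann. Inst. Fourier 69 (2019).

\bibitem[CE]{CE} K. Cieliebak and Y. Eliashberg, \textit{From Stein to Weinstein and back}, Amer. Math. Soc., 2012.

\bibitem[CM]{CM} S. Courte and P. Massot, \textit{Contactomorphism groups and Legendrian flexibility}, preprint, 2018.

\bibitem[DG]{DG} F. Ding and H. Geiges, \textit{A Legendrian surgery presentation of contact 3--manifolds}, Math. Proc. Cambridge Philos. Soc. 136 (2004).

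\bibitem[EM]{EM} Y. Eliashberg and N. Mishachev, \textit{Introduction to the $h$--principle}, Amer. Math. Soc., 2002.

\bibitem[EP]{EP} Y. Eliashberg and L. Polterovich, \textit{Partially ordered groups and geometry of contact transformations}, Geom. Funct. Anal. 10 (2000).

\bibitem[Ge]{Ge} H. Geiges, \textit{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem[Gi]{Gi} E. Giroux, \textit{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM, Vol. II, Beijing, 2002.

\bibitem[Gr]{Gr} M. Gromov, \textit{Partial differential relations}, Springer, 1986.

\bibitem[He]{He} J. Hedicke, \textit{A non--orderable overtwisted contact structure on the sphere}, arXiv:2608.12102.

\bibitem[HS]{HS} J. Hedicke and E. Shelukhin, \textit{Non--orderability and the contact Hofer norm}, arXiv:2411.19887.

\bibitem[HMP]{HMP} L. Hern\'andez--Corbato, L. Mart\'in--Merch\'an and F. Presas, \textit{Tight neighborhoods of contact submanifolds}, arXiv:1802.07006.

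\bibitem[LM]{LM} F. Lalonde and D. McDuff, \textit{The geometry of symplectic energy}, Ann. of Math. 141 (1995).

\bibitem[Mu]{Mu} E. Murphy, \textit{Closed exact Lagrangians in the symplectization of contact overtwisted disks}, preprint, 2013.

\bibitem[PN]{PN} \'A. del Pino and L. Nakamura, \textit{The size of an overtwisted disk}, arXiv:2610.35755.

\end{thebibliography}

\end{document}
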